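\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}\def\R{{\mathbb R}}
\def\A{{\mathbb A}}\def\D{{\mathbb D}}
\def\e{\varepsilon}\def\pa{\partial}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cZ{\mathcal Z}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Zero entropy and integrability]{On the approximation of zero entropy maps by integrable ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katok asked whether every conservative surface diffeomorphism with zero topological entropy is a limit of integrable systems. We call a zero entropy map tamely integrable if some iterate has a smooth first integral without flat points, or a dense set of invariant circles. For this notion we prove that the answer is negative on every compact surface, in the $C^r$ topology for $4\leq r\leq\infty$, and that counterexamples accumulate on every zero entropy map with a non-constant smooth first integral. On the disc, for first integrals without flat points, the answer is already negative in the $C^{1+\gamma}$ topology. We also answer a question of Katok and Krikorian: the irrational invariant circles of a smooth twist map with zero entropy need not be of class $C^{1+\gamma}$ for any $\gamma>0$.
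\end{abstract}

\maketitle

\section{Introduction}

A theorem of A. Katok \cite{Ka80} asserts that a smooth surface diffeomorphism with positive topological entropy has a horseshoe. One expects conservative maps without horseshoes to be simple, and Katok asked whether every area preserving surface diffeomorphism with zero topological entropy is a limit of integrable systems (\cite[Problem 1]{KaP}, see also \cite{Br}). We show that in smooth topologies the answer is negative as soon as a mild restriction is put on the singularities of the integrable systems. The obstruction is carried by a non-split separatrix.

Let $S$ be a compact connected oriented surface, possibly with boundary, endowed with a smooth area form. We denote by $\cD(S)$ the group of its smooth symplectic diffeomorphisms and by $\cZ(S)$ the subset of those with zero topological entropy. A {\it first integral} of a map is a function constant on its orbits. A smooth function is {\it flat} at a point if all its derivatives of positive order vanish there. We say that $g\in\cZ(S)$ is {\it tamely integrable} if for some $m\geq1$ at least one of the following holds:
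\begin{itemize}
\item[(I1)] $g^m$ has a smooth first integral with no flat point;
\item[(I2)] the Jordan curves invariant by $g^m$ cover a dense subset of $S$.
\end{itemize}

Condition (I1) covers non-constant real analytic integrals and Morse--Bott integrals.\footnote{It forces zero entropy by itself. A first integral is constant on the invariant manifolds of a saddle. If there is a transverse homoclinic point, these manifolds accumulate on themselves and the integral is flat at the saddle.} Condition (I2) is purely topological. It holds if some iterate of $g$ is the time-1 map of an autonomous Hamiltonian, however degenerate. It holds for the conjugates of rotations used by Anosov and Katok \cite{AK}. It also holds if $g$ preserves a foliation by circles of finitely many open annuli with dense union.

Our main result is the following.

\begin{Main}\label{theo:A}
Let $f\in\cZ(S)$ have a non-constant smooth first integral (for example $f=id$). Then $f$ is a $C^\infty$-limit of maps $f_1\in\cZ(S)$, each of which has a $C^4$-neighborhood in $\cD(S)$ containing no tamely integrable map.
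\end{Main}

The failure is therefore typical. Consider the tamely integrable maps that have a non-constant smooth first integral. By Theorem \ref{theo:A}, their $C^\infty$-closure meets $\cZ(S)$ in a closed {\it nowhere dense} subset of $\cZ(S)$.

As recalled in \cite{Br}, the natural topologies for Katok's question start at $C^{1+\gamma}$, where entropy is lower semicontinuous. On the closed disc $\D$ we reach this threshold for the notion (I1).

\begin{Main}\label{theo:B}
There exists $f\in\cZ(\D)$ such that, for every $\gamma>0$ and every $g\in\cD(\D)$ which is $C^{1+\gamma}$-close enough to $f$, each smooth first integral of each iterate of $g$ is flat along an arc of $\pa\D$.
\end{Main}

Our last result concerns twist maps of $\A=\T\times[0,1]$, where $\T=\R/\Z$. Angenent \cite{An} proved that an area preserving twist map with zero entropy has an invariant circle for every rotation number in its rotation interval. Katok and Krikorian \cite[Section 1]{KK} asked to what extent these maps are integrable, and in particular whether this $C^0$-integrability improves to $C^k$-integrability.

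\begin{Main}\label{theo:C}
Let $\alpha\in(0,1)$ be a Liouville number. Arbitrarily $C^\infty$-close to $f_*(x,y)=(x+y,y)$ there is a twist map $f\in\cZ(\A)$ such that:
\begin{itemize}
\item[(a)] its invariant circle of rotation number $\alpha$ is not $C^{1+\gamma}$ for any $\gamma>0$;
\item[(b)] all its $C^1$ first integrals are constant;
\item[(c)] it is not a $C^4$-limit of tamely integrable maps.
\end{itemize}
\end{Main}

By KAM theory, (a) is impossible near $f_*$ when $\alpha$ is Diophantine.

\begin{rem}
Katok's question does not come with a precise definition of integrability. The most permissive reading, adopted in \cite{Br}, only requires a first integral which is not constant on any open set. {\it We do not settle the question in that reading}: our examples have such an integral, flat along a separatrix, or are limits of maps that do. Theorem \ref{theo:A} shows that a positive answer in the smooth topology would have to allow flat integrals and island chains of unbounded periods. We also leave open the real analytic case, and whether the circle in (a) can fail to be $C^1$.
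\end{rem}

Earlier work on Katok's question concerns weaker topologies. Bramham \cite{Br} proved that smooth irrational pseudo-rotations of the disc are uniform limits of periodic diffeomorphisms. Franks and Handel \cite{FH} described the topological structure of zero entropy maps of the sphere. Brandenbursky and Khanevsky \cite{BK} found zero entropy Hamiltonian diffeomorphisms which are not $C^0$-limits of autonomous ones; see \cite{Kh} for the Hofer metric. Irregular irrational circles of twist maps were constructed in low regularity in \cite{Ar}, \cite{AF}, and in class $C^\infty$ by Wang \cite{W}. The point of Theorem \ref{theo:C} is that the entropy vanishes.

\bigskip\noindent{\it On the proofs of Theorems \ref{theo:A}, \ref{theo:B}, \ref{theo:C}.--}
Near a saddle there is a local first integral $h$. It can be transported along a homoclinic loop from either end, and the two results need not agree. The term of order one in $h$ of their difference is given by Mather's invariant of the one-dimensional dynamics on the loop (see \cite{Yo}). When it is large it can create an instability zone \cite[Theorem B]{KK}; when it is small the loop is accumulated by KAM circles \cite{KK}, \cite{KW}.

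For Theorem \ref{theo:A} we make this term vanish and prescribe a non-zero term of order two. We study the result with the first return map of \cite{KK} (compare the separatrix map of \cite{TZ}), see Section \ref{sec:2}. This map has resonances at all depths. Their size is a power of $h$, but their separatrices split only at order $h^\infty$, so the splitting can be removed by a {\it flat} correction. We find this correction in Section \ref{sec:3} with a resonant Normal Form in the spirit of Nekhoroshev \cite{Nek}, in which more and more resonances are treated as $h\to0$. The corrected map has zero entropy. In Sections \ref{sec:4} and \ref{sec:5} we show that the term of order two survives $C^4$-perturbations and forces infinitely many island chains.

For Theorem \ref{theo:B} (Section \ref{sec:6}) we put a term of order one on the boundary, where no perturbation can break the connection. We cancel it along an interior connection, using flat fixed points to switch off the twist in between. Theorem \ref{theo:C} (Section \ref{sec:7}) is a Baire argument in the manner of \cite{AK}.

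\section{Separatrices and first return maps}\label{sec:2}

In this Section we create a separatrix by a small perturbation and explain how to prescribe the first return map near it.

We write $R_t(x,y)=(x+t,y)$, and $\phi^t_H$ for the flow of $\dot x=\pa_yH$, $\dot y=-\pa_xH$. We fix a smooth non-decreasing function $\theta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. A map of a possibly non-compact space is said to have zero entropy if all its invariant probability measures have zero entropy. Autonomous Hamiltonian flows on surfaces have zero entropy, since their recurrent orbits are closed.

\subsection{Regular annuli}\label{sec:2.1}
A {\it regular annulus} of period $k$ for $f$ is an open annulus $A$ such that $A,\dots,f^{k-1}(A)$ are disjoint, $f^k(A)=A$, and
$$F:=f^k|_A:(x,y)\mapsto(x+\rho(y),y)$$
in smooth coordinates $(x,y)\in\T\times J$ in which the area form is $\pm dx\wedge dy$.

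A map $f$ with a non-constant smooth first integral $E$ has a regular annulus. Indeed, $f$ commutes with the Hamiltonian flow of $E$ and permutes the components of a regular level. Near a component which is a circle, use action-angle coordinates. Near a component which is an arc, an iterate of $f$ is the identity and any small annulus will do. If only $f^m$ has such an integral $E$, one of the elementary symmetric functions of $E,\dots,E\circ f^{m-1}$ is a non-constant integral of $f$.

Let $F'$ be a symplectic diffeomorphism of $A$ equal to $F$ outside a compact set. To {\it replace $F$ by $F'$} means to replace $f$ by $(F'\circ F^{-1})\circ f$, where $F'\circ F^{-1}$ is extended by the identity. The new map has first return map $F'$ on $A$ and agrees with $f$ outside the orbit of $A$. It has zero entropy if $f$ and $F'$ do.

\subsection{Inserting a pendulum}\label{sec:2.2}
After a small change of $\rho$ we can assume that $\rho(y_0)=p/q$ (in lowest terms) and $\rho'(y_0)\neq0$, with $y_0$ as close as we wish to any given point. Reversing $y$ and shrinking $A$, we assume $\rho'>0$ on $J$. Let $\beta\in C_c^\infty(J)$ be equal to $1$ near $y_0$. For $\eta>0$ set
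\begin{equation}\label{eq:pend}
H(x,y)=\int_{y_0}^y\Big(\rho-\frac pq\Big)+\eta\,\beta(y)(\cos2\pi qx-1),\qquad F_0=R_{p/q}\circ\phi^1_H.
\end{equation}
Since $H$ is $R_{1/q}$-invariant, $F_0^q=\phi_H^q$ and $F_0$ has zero entropy. Moreover $F_0=F$ outside a fixed compact set, and $F_0\to F$ as $\eta\to0$. For small $\eta$, $\pa_yH$ has the sign of $y-y_0$, and the critical points of $H$ are $q$ centers and $q$ saddles $P_i=(i/q,y_0)$. The level $\{H=0\}$ is the union of two graphs through the saddles. We call $\Sigma$ the upper one; the flow moves along it from left to right.

The levels of $H$ near a center bound discs. Hence, after a first replacement of this kind, we have a regular annulus which {\it separates} $S$. From now on we assume that $A$ separates $S$, and we define $H$ and $F_0$ on it.

\subsection{Prescribing the first return map}\label{sec:2.3}
Let $\bar f_0$ be the map induced by $\phi_H^1$ on $A/R_{1/q}$. Near a piece of $\Sigma$ we use the area preserving coordinates $(\tau,h)$, where $h=H$ and $\tau$ is the flow time from the vertical $x=1/(2q)$. For small $h_0$ they are defined on a box
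$$\cB=\{-3<\tau<6,\ |h|<h_0\},$$
in which $\bar f_0(\tau,h)=(\tau+1,h)$.

For $0<|h|<h_0$ the flow line through $(0,h)$ is closed and crosses $\cB$ once per period. Let $T(h)$ be its period. By the isochore Morse lemma \cite{CV}, there are symplectic coordinates $(\xi,\zeta)$ near the saddle in which $H$ is a function of $\xi\zeta$ with non-zero derivative. Consequently, on each side of $h=0$,
\begin{equation}\label{eq:T}
T(h)=a_1(h)\ln(1/|h|)+a_2(h),\qquad a_1(0)>0,
\end{equation}
with $a_1,a_2$ smooth up to $h=0$. We identify the fundamental domain $\cF=\cB\cap\{-2\leq\tau<-1\}$ with $\T\times(-h_0,h_0)$.

\begin{lemma}\label{lem:surgery}
Let $(K_s)_{s\in[0,1]}$ be a smooth Hamiltonian with compact support in $\T\times(-h_0,h_0)$, vanishing on $\{h=0\}$, with $|\pa_hK|<1$. Let $\Psi$ be its time-1 map, lifted to $\R\times(-h_0,h_0)$. There is a symplectic diffeomorphism $\bar f$, equal to $\bar f_0$ outside $\cB\cap\{-1\leq\tau\leq3\}$, which preserves $\Sigma$ and satisfies
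$$\bar f^6(z)=\Psi(z)+(6,0)\qquad(z\in\cF).$$
It tends to $\bar f_0$ in the $C^\infty$ topology when $K$ tends to $0$.
\end{lemma}

\begin{proof}
The time-1 map $\Xi$ of $\theta(\tau)K_s$ is the identity for $\tau\leq0$ and equals $\Psi$ for $\tau\geq2$. Since $\Psi$ commutes with $R_1$, the map $\Xi\circ R_1\circ\Xi^{-1}$ equals $R_1$ for $\tau\leq-1$ and for $\tau\geq3$. Use it in $\cB$, and $\bar f_0$ elsewhere.
\end{proof}

On a closed flow line, the points of coordinates $\tau$ and $\tau-T(h)$ coincide. The first return map of $\bar f$ to $\cF\setminus\{h=0\}$ is therefore
\begin{equation}\label{eq:R}
\cR=\phi^1_{H_0}\circ\Psi,\qquad\text{where }H_0=H_0(h),\quad H_0'=-T.
\end{equation}
Let $\hat f$ be the lift of $\bar f$ to $A$ which equals $\phi^1_H$ outside the preimage of $\cB$, and set
\begin{equation}\label{eq:F1}
F_1=R_{p/q}\circ\hat f.
\end{equation}
An orbit of $\bar f$ either avoids $\cB$, or lies in $\Sigma$, or returns infinitely often to $\cF\setminus\{h=0\}$. By Abramov's formula, {\it $F_1$ has zero entropy if $\cR$ has}.

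\section{Resonant Normal Forms}\label{sec:3}

We now choose $K$ so that $\cR$ has zero entropy although $K$ is not flat along $\{h=0\}$. Fix $b\in C_c^\infty((0,1))$ with $\int b=1$.

\begin{prop}\label{prop:nf}
If $h_0$ is small, there are Hamiltonians $K^\e$ as in Lemma \ref{lem:surgery}, defined for small $\e>0$ and tending to $0$ in the $C^\infty$ topology as $\e\to0$, such that:
\begin{enumerate}
\item $K_s^\e(\tau,h)-\e b(s)h^2\cos2\pi\tau$ vanishes to infinite order along $\{h=0\}$;
\item on each side of $\{h=0\}$, $\cR$ is smoothly conjugate to a map $M$ of the following type. The half-cylinder is a locally finite union of $M$-invariant annuli bounded by circles $h={\rm cst}$. On each of them $M=R_{-r}\circ\phi^1_{H_r}$, where $r$ is rational and $H_r$ is an autonomous $R_r$-invariant Hamiltonian with nowhere dense critical set.
\end{enumerate}
In particular $\cR$ has zero entropy.
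\end{prop}

We treat the two sides separately.

\subsection{Symbols}
By \eqref{eq:T}, $c(h):=hT'(h)$ tends to $-a_1(0)$ and is of the form $c_1(h)+hc_2(h)\ln|h|$ with $c_1,c_2$ smooth. Such functions are bounded and stable under $h\pa_h$. For small $h_0$, $\omega=T(h)$ is thus a coordinate, with range $(\omega_0,\infty)$, and
$$\pa_h=h^{-1}c\,\pa_\omega,\qquad |h|\asymp e^{-\omega/a_1(0)}.$$
All $\omega$-derivatives of $c$ and $1/c$ are bounded, and those of $h^{\pm1}$ are $O(|h|^{\pm1})$.

Let $\cS^j$ be the space of smooth functions of $(s,\tau,\omega)\in\T^2\times[\omega_0,\infty)$ each of whose derivatives is $O(\omega^C|h|^j)$, with $C$ depending on the derivative. The elements of $\cS^\infty=\bigcap_j\cS^j$ are the smooth functions of $(s,\tau,h)$ which vanish to infinite order on $\{h=0\}$. With $\{u,v\}=\pa_\tau u\,\pa_hv-\pa_hu\,\pa_\tau v$ and
$$\cL=\pa_s-\omega\pa_\tau,$$
we have $\{\cS^i,\cS^j\}\subset\cS^{i+j-1}$ and $\cL\cS^j\subset\cS^j$.

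Suppose that $\chi\in\cS^2$ vanishes near $\omega_0$, and let $\phi^t_\chi$ be its flow with $s$ frozen. In the coordinates $(\tau,\omega)$ the vector field has components in $\cS^1$. For $0\leq t\leq1$, $\phi_\chi^t$ therefore moves $\omega$ by a bounded amount and has bounded derivatives in $(s,\tau,\omega)$. Hence composition with $\phi^t_\chi$ preserves every $\cS^j$, with bounds depending only on those of $\chi$.

\subsection{The homological equation}
Call a rational $r\geq2$ {\it active} if its denominator $d(r)$ is at most $r$. Its {\it band} is
$$B_r=\{|\omega-r|\leq\delta_r\},\qquad\delta_r=1/(10r^2).$$
Distinct active rationals satisfy $|r-r'|\geq1/(rr')$, so the bands are disjoint. A function is {\it resonant} if it has the form
$$W=W_*(\omega)+\sum_{r\ \rm active}W_r(\tau+rs,\omega),$$
where $W_r$ is $1/d(r)$-periodic in its first variable and is supported in the interior of $B_r$.

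\begin{lemma}\label{lem:hom}
Let $u\in\cS^j$ be a trigonometric polynomial in $\tau$. There are $\chi,W\in\cS^j$, trigonometric polynomials in $\tau$, with $W$ resonant, such that $W-\cL\chi=u$ for all large $\omega$.
\end{lemma}

\begin{proof}
Write $u=\sum_{|n|\leq d,\,l\in\Z}u_{n,l}(\omega)e^{2\pi i(n\tau+ls)}$. Let $\psi\in C_c^\infty((-1,1))$ equal $1$ on $[-1/2,1/2]$. Set $\psi_{0,0}=1$, set $\psi_{n,l}(\omega)=\psi((\omega-r)/\delta_r)$ if $n\neq0$ and $r=l/n$ is active, and set $\psi_{n,l}=0$ otherwise. Define $\chi_{0,0}=0$ and
$$W_{n,l}=\psi_{n,l}u_{n,l},\qquad\chi_{n,l}=-\frac{(1-\psi_{n,l})u_{n,l}}{2\pi i(l-n\omega)}.$$
If $\omega\geq d+2$, every $l/n$ with $0<|n|\leq d$ and $|l/n-\omega|\leq1$ is active. Hence $|l-n\omega|\geq C^{-1}\omega^{-2}$ on the support of $1-\psi_{n,l}$. The derivatives of $\psi_{n,l}$ grow polynomially in $\omega$. The $u_{n,l}$ decay faster than any power of $l$, with the bounds of $\cS^j$. After multiplication by $\theta(\omega-d-2)$, both series therefore belong to $\cS^j$. Finally $W$ is resonant, because $n\tau+ls=n(\tau+rs)$ and $d(r)$ divides $n$.
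\end{proof}

\subsection{Proof of Proposition \ref{prop:nf}}
Let $\chi,W\in\cS^2$ vanish near $\omega_0$. The change of variables $\phi^1_\chi$ is $1$-periodic in $s$. It pulls back the time dependent Hamiltonian $H_0+W$ to
$$(H_0+W)\circ\phi^1_\chi-\int_0^1(\pa_s\chi)\circ\phi^t_\chi\,dt.$$
Since $\{H_0,\chi\}=\omega\pa_\tau\chi$, this Hamiltonian is $H_0+Q$ with
\begin{equation}\label{eq:Q}
Q=W\circ\phi^1_\chi-\int_0^1(\cL\chi)\circ\phi^t_\chi\,dt.
\end{equation}
The time-1 maps of $H_0+Q$ and $H_0+W$ are conjugate. Put $Lu=\{u,\chi\}$. Taylor's formula gives, for every $N$,
\begin{equation}\label{eq:taylor}
Q\equiv\sum_{n<N}\frac{L^nW}{n!}-\sum_{n<N}\frac{L^n\cL\chi}{(n+1)!}\pmod{\cS^{N+2}}.
\end{equation}

We want $W$ resonant and $Q\equiv\e P\pmod{\cS^\infty}$, where
$$P=b(s)h^2\cos2\pi(\tau+s\omega)\qquad(0\leq s\leq1)$$
is extended periodically in $s$. Note that $P\in\cS^2$. Substitute formal series $\chi=\sum_{j\geq1}\e^j\chi_j$ and $W=\sum_{j\geq1}\e^jW^{(j)}$ in \eqref{eq:taylor}, with coefficients of order $j$ in $\cS^{j+1}$ and polynomial in $e^{\pm2\pi i\tau}$. The coefficient of $\e^j$ is
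$$W^{(j)}-\cL\chi_j+U_j,$$
where $U_1=0$ and $U_j\in\cS^{j+1}$ is a trigonometric polynomial in $\tau$ determined by the earlier terms. By Lemma \ref{lem:hom} we can choose $\chi_j$ and resonant $W^{(j)}$ inductively so that, for large $\omega$, this coefficient is $P$ when $j=1$ and $0$ when $j\geq2$.

Choose $\omega_j\geq\omega_0+j$ so large that the derivatives of order at most $j$ of $\theta(\omega-\omega_j)\chi_j$ and $\theta(\omega-\omega_j)W^{(j)}$ are bounded by $2^{-j}|h|^j$. Define
$$\chi=\sum_j\e^j\theta(\omega-\omega_j)\chi_j,\qquad W=\sum_j\e^j\theta(\omega-\omega_j)W^{(j)}.$$
These sums are locally finite and vanish near $\omega_0$, and $W$ is resonant. Uniformly in $\e\in(0,1]$, $\chi/\e$ and $W/\e$ are bounded in $\cS^2$, and $\chi,W$ differ from the $N$-th partial sums of the formal series by elements of $\cS^{N+2}$. Functions with bounded support in $\omega$ lie in $\cS^\infty$. So \eqref{eq:taylor} shows that $Q-\e P$ belongs to $\cS^\infty$, uniformly in $\e$. By \eqref{eq:Q}, $Q$ vanishes near $\omega_0$ and tends to $0$ with $\e$.

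Set
$$K^\e_s=Q_s\circ\phi^s_{H_0},\qquad\text{that is}\qquad K_s^\e(\tau,h)=Q(s,\tau-s\omega,h)\quad(0\leq s\leq1).$$
Then $K^\e-\e b(s)h^2\cos2\pi\tau$ vanishes to infinite order on $\{h=0\}$. The Hamiltonians built on the two sides thus form one smooth Hamiltonian with compact support in $\T\times(-h_0,h_0)$, and (1) holds. The family $K^\e$ is bounded in $C^\infty$ and tends to $0$ pointwise, hence in $C^\infty$.

By construction $\cR=\phi^1_{H_0}\circ\Psi$ is the time-1 map of $H_0+Q$. It is conjugate to the time-1 map $M$ of $H_0+W$. Between the bands, $M=\phi^1_{H_0+W_*}$ and we take $r=0$. Each band $\T\times B_r$ is invariant, and in the variable $\tau+rs$ the motion there is given by the autonomous Hamiltonian
$$H_r=H_0+rh+W_*+W_r.$$
Thus $M=R_{-r}\circ\phi^1_{H_r}$, with $H_r$ invariant by $R_r$. Finally $|H_0''|\asymp1/|h|$ while $\pa_h^2W=O(\e\omega^C)$. For small $\e$ we get $\pa_h^2H_r\neq0$, so the critical set of $H_r$ lies in a graph. This proves (2). \hfill$\Box$

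\medskip
We fix a small $\e>0$, define $F_1$ by \eqref{eq:F1} with $K=K^\e$, and let $f_1$ be the map obtained by replacing $F$ by $F_1$. Then $f_1\in\cZ(S)$, and $f_1$ can be taken as $C^\infty$-close to $f$ as we wish.

\section{A second order invariant of the separatrix}\label{sec:4}

The purpose of this Section is to turn the term $\e h^2\cos2\pi\tau$ into an open condition.

Let $g\in\cD(S)$ be $C^4$-close to $f_1$ and let $G=g^k$. Lift $F_1$ to $\R\times J$ so that $P_i\mapsto P_{i+p}$, and let $\tilde G$ be the nearby lift of $G$. Choose integers $q'\geq0$ and $p'$ with $q'p-p'q=1$, and define the commuting maps
$$\Theta=\tilde G^q-(p,0),\qquad\Lambda=\tilde G^{q'}-(p',0).$$
When $g=f_1$ they are $\Theta_1=\hat f^q$, which fixes each saddle, and $\Lambda_1=R_{1/q}\circ\hat f^{q'}$, which sends $P_i$ to $P_{i+1}$.

\begin{lemma}\label{lem:integral}
There is a neighborhood $V$ of $P_0$ such that, for $g$ close enough to $f_1$, there is a $C^2$ function $H_g$ on $V$ with $H_g\circ\Theta=H_g$ on $V\cap\Theta^{-1}(V)$. Moreover $H_g\to H$ in $C^2(V)$ as $g\to f_1$ in the $C^4$ topology.
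\end{lemma}

\begin{proof}See Appendix \ref{app}.\end{proof}

Let $z_*$ be the point of $\Sigma$ between $P_0$ and $P_1$ with $\tau=-7/4$. Fix $n$ so large that the arc of $\Sigma$ from $\Lambda_1^{-1}\Theta_1^nz_*$ to $\Theta_1^{-n}z_*$, which passes through $P_0$, lies in $V$. Near $z_*$ define
\begin{equation}\label{eq:Delta}
\Delta_g=H_g\circ\Lambda^{-1}\circ\Theta^n-H_g\circ\Theta^{-n}.
\end{equation}

\begin{prop}\label{prop:two}
There is a rectangle $U$ centered at $z_*$ such that, for $g$ in a $C^4$-neighborhood of $f_1$, $\Delta_g$ has at most two zeros on each vertical segment of $U$.
\end{prop}

\begin{proof}
As $g\to f_1$, $\Delta_g$ converges in $C^2$ near $z_*$ to
$$\Delta=H\circ R_{-1/q}\circ\hat f^{qn-q'}-H\circ\hat f^{-qn}.$$
The backward orbit in this formula does not meet the perturbed region, and the forward orbit crosses it once. By Lemma \ref{lem:surgery} and Proposition \ref{prop:nf}(1),
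$$\Delta=h\circ\Psi-h=2\pi\e h^2\sin2\pi\tau+O(h^3).$$
Hence $\pa_y^2\Delta(z_*)=4\pi\e(\pa_yH(z_*))^2>0$. On a small rectangle, $\pa_y^2\Delta_g>0$ for all $g$ close to $f_1$.
\end{proof}

We shrink $U$ freely below. We take its base small compared with its height, so that $\Sigma$ crosses it from left to right.

\section{Proof of Theorem \ref{theo:A}}\label{sec:5}

\subsection{Invariant circles of twist maps}\label{sec:5.1}
Let $G$ be an area preserving positive twist map of a compact annulus bounded by two invariant graphs. We use the following classical facts; see \cite[Chapters I, II]{He} and \cite{MF} for (T1)--(T3).
\begin{itemize}
\item[(T1)] (Birkhoff) An essential Jordan curve invariant by $G^m$, $m\geq1$, is a graph.\footnote{Birkhoff's theorem holds for compositions of positive twist maps. The images of the curve by $G^{\pm1}$ are then also graphs, which gives the Lipschitz bound.} Its Lipschitz constant is bounded in terms of the $C^1$-norm and the twist of $G$. Uniform limits of invariant graphs are invariant, and rotation numbers pass to the limit.
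\item[(T2)] Invariant graphs with different rotation numbers are disjoint and ordered like these numbers. There is at most one invariant graph $\Gamma_\alpha$ for each irrational $\alpha$.
\item[(T3)] Invariant graphs with the same rational rotation number have the same periodic points. In particular they intersect.
\item[(T4)] (Angenent \cite{An}) If $G$ has zero entropy, every number between the two boundary rotation numbers is the rotation number of an invariant graph.
\end{itemize}

Choose $y_-<y_0<y_+$ such that $\rho(y_\pm)$ are of constant type and $F_1=F$ outside a compact subset of $\T\times(y_-,y_+)$. Since $F_1$ is close to $F$, it is a positive twist map. Let $g\in\cZ(S)$ be $C^4$-close to $f_1$. As $A$ separates $S$ and $g$ preserves area, $G=g^k$ is an exact twist map near $\T\times[y_-,y_+]$. By Herman's invariant curve theorem in class $C^{3+\gamma}$ \cite[Chapter IV]{He}, it has invariant graphs near $\{y=y_\pm\}$ with rotation numbers $\rho(y_\pm)$. We apply (T1)--(T4) between them.

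For rational $r$ define
$$\Gamma_r^+=\lim_{\alpha\downarrow r}\Gamma_\alpha,\qquad\Gamma_r^-=\lim_{\alpha\uparrow r}\Gamma_\alpha.$$
Let $I_r$ be the open set of points lying strictly between these two graphs. It is invariant, and all its points have rotation number $r$.

\begin{lemma}\label{lem:close}
If $g$ is close enough to $f_1$ and $\delta$ is small enough, all invariant graphs of $G$ with rotation number in $(p/q,p/q+\delta)$ lie in a prescribed neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
On such a graph $\Theta$ moves every point to the right. A limit of such graphs, as $g\to f_1$ and $\delta\to0$, is an $F_1$-invariant graph $\Gamma$ of rotation number $p/q$ on which $\Theta_1$ moves no point to the left. By (T3) its periodic points are those of $\Sigma$, namely the saddles. The arc of $\Gamma$ between $P_i$ and $P_{i+1}$ is therefore attracted by $P_{i+1}$ from the left. It lies on the left stable branch of $P_{i+1}$, so $\Gamma=\Sigma$.
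\end{proof}

\subsection{Island chains}
For large $N$ set
$$q_N=Nq-q',\qquad r_N=\frac{Np-p'}{q_N}=\frac pq+\frac1{qq_N},\qquad\Theta_N=\Theta^N\circ\Lambda^{-1}.$$
The fraction $r_N$ is in lowest terms, and $\Theta_N=\tilde G^{q_N}-(q_Nr_N,0)$.

\begin{prop}\label{prop:islands}
Let $g\in\cZ(S)$ be $C^4$-close enough to $f_1$. Each vertical segment of $U$ meets $I_{r_N}$ for all but finitely many $N$.
\end{prop}

\begin{proof}
For large $N$ the graphs $\Gamma^\pm_{r_N}$ cross $U$, by Lemma \ref{lem:close}. Suppose that they meet a given vertical segment of $U$ at the same point $z$. The map $\Theta_N$ moves no point of $\Gamma^+_{r_N}$ to the left, and no point of $\Gamma^-_{r_N}$ to the right. Hence $\Theta_Nz=z$.

Consider the points $z_j=\Lambda^{-1}\Theta^jz$ for $n\leq j\leq N-n$. They lie on $\Gamma^+_{r_N}$, their abscissae increase with $j$, and
$$z_n=\Lambda^{-1}\Theta^nz,\qquad z_{N-n}=\Theta^{-n}z.$$
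By the choice of $n$ and Lemma \ref{lem:close}, the arc of $\Gamma^+_{r_N}$ between these two points lies in $V$. Lemma \ref{lem:integral} gives $H_g(z_n)=H_g(z_{N-n})$, that is $\Delta_g(z)=0$. Different values of $N$ give different points $z$, since the rotation numbers differ. By Proposition \ref{prop:two}, this happens for at most two large $N$.
\end{proof}

It remains to show that a map $g$ as in Proposition \ref{prop:islands} satisfies neither (I1) nor (I2).

\subsection{Failure of (I1)}
Let $E$ be a smooth first integral of $g^m$, hence of $G^m$. On each $\Gamma_\alpha$ all orbits of $G^m$ accumulate on the same minimal set, so $E$ is constant on $\Gamma_\alpha$. By continuity it is constant on each $\Gamma_r^\pm$, and by (T3) it takes the same value on $\Gamma_r^+$ and $\Gamma_r^-$.

By Proposition \ref{prop:islands} and Rolle's theorem, $\pa_yE$ has infinitely many zeros on each vertical segment of $U$. They converge to the point where this segment meets $\Gamma^+_{p/q}$. All the derivatives $\pa_y^jE$, $j\geq1$, thus vanish on $\Gamma^+_{p/q}\cap U$. Since $E$ is constant on this Lipschitz arc, it is flat along it.

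\subsection{Failure of (I2)}
Given $m$, choose $N$ with $q_N>m$ and $I:=I_{r_N}\neq\emptyset$. Assume that the $g^m$-invariant Jordan curves cover a dense subset of $I$, and let $C$ be such a curve meeting $I$. It is invariant by $G^m$.

The curve $C$ meets no $\Gamma_\alpha$. Otherwise it would contain a minimal set of $G^m$ without periodic points, lying in $\Gamma_\alpha$. The circle homeomorphism $G^m|_C$ would have an irrational rotation number, and all its orbits would accumulate on this set. This is impossible for an orbit in $I$. So $C$ lies between $\Gamma^-_{r_N}$ and $\Gamma^+_{r_N}$.

If $C$ were inessential in the annulus, $\tilde G^m$ would send a lift of $C$ to an integer translate. Then $mr_N\in\Z$, contradicting $q_N>m$. Hence $C$ is essential, and by (T1) it is a uniformly Lipschitz graph. By compactness, {\it every} point of $I$ lies on a $G^m$-invariant graph of rotation number $mr_N$.

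On such a graph, the recurrent points of $G^{mq_N}$ are fixed. By Poincar\'e recurrence, $G^{mq_N}$ is the identity on $I$, hence on its closure. The upper end of a maximal vertical segment of $I$ is then a periodic point of $\Gamma^+_{r_N}$ which does not belong to $\Gamma^-_{r_N}$. This contradicts (T3) and completes the proof of Theorem \ref{theo:A}. \hfill$\Box$

\section{Proof of Theorem \ref{theo:B}}\label{sec:6}

We first build a flow on $\D=\{x^2+y^2\leq1\}$ whose passage times are integers on long ranges of energies. We then insert two perturbations which cancel each other.

\subsection{A flow with prescribed passage times}
Let $\kappa$ be the odd function equal to $\exp(-y^{-1/2})$ for $y>0$. Let $a(x)\geq0$ be a smooth function vanishing exactly on two intervals $Z_1\subset(-1/2,0)$ and $Z_2\subset(0,1/2)$. Using a partition of unity, choose a smooth Hamiltonian $H$ on $\D$, odd in $y$ and positive on the open upper half-disc, such that:
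\begin{itemize}
\item $H=y(1-x^2-y^2)$ near $\pa\D$;
\item $H=a(x)y+\kappa(y)$ near $[-1/2,1/2]\times\{0\}$;
\item $\pa_yH>0$ on the rest of the open horizontal diameter.
\end{itemize}
The points $(\pm1,0)$ are saddles. For small $h>0$ the level $\{H=h\}$ is one closed orbit, close to the boundary of the upper half-disc. Let $t_1(h)$ be the time it takes to go from the vertical axis near $(0,1)$ to the vertical axis near $(0,0)$, and let $t_2(h)$ be the time it takes to come back. Along the way it passes $Z_1$ and $Z_2$ respectively. Write $u=\ln(1/h)$.

\begin{lemma}\label{lem:times}
One can modify $H$ near $(Z_1\cup Z_2)\times\{0\}$, keeping it smooth, odd in $y$ and with the same description of its small levels, so that for all large $n$
$$t_1\in\Z\ \text{ for }u\in[10n+4,10n+11],\qquad t_2\in\Z\ \text{ for }u\in[10n-1,10n+6].$$
\end{lemma}

\begin{proof}
Call a function of $u$ {\it moderate} if each of its derivatives is $O(u^C)$ for some $C$. Over $[-1/2,1/2]$ the level $\{H=h\}$ near the diameter is a graph $y=y(x,u)$, with $y\leq u^{-2}$. On it,
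$$y\pa_yH\geq h,\qquad|(y\pa_y)^jH|\leq C_ju^jh;$$
the second bound holds because $v^je^{-v}$ decreases for large $v=y^{-1/2}\geq u$. By the inverse function theorem, $y(x,u)$ is moderate uniformly in $x$, and $|\pa_uy|\leq y\leq u^{-2}$. The time spent between two verticals is $\pa_h\int y\,dx$. The rest of $t_i$ has the form \eqref{eq:T}. Hence $ht_i$ is moderate and is $O(u^{-2})$.

Choose smooth functions $T_i\geq t_i$ of $u$ such that $hT_i$ is moderate and is $O(u^{-2})$, and $T_i$ is a constant integer on each of the required intervals. For instance, take the integer part of $Ce^{10n}n^{-2}$ on the $n$-th interval, with $C$ large, and interpolate with $\theta$. Let $\beta_i\geq0$ be smooth, supported in the interior of $Z_i$, with integral $1$. Over $Z_i$ the levels are the lines $y=u^{-2}$. Replace them by
\begin{gather*}
y=u^{-2}+\beta_i(x)Y_i(u),\\
Y_i(u)=\theta(u-u_0)\int_u^\infty\theta(v-u_1)e^{-v}(T_i-t_i)(v)\,dv,
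\end{gather*}
where $u_0$ is large and $u_1\gg u_0$. The $u$-derivative of $u^{-2}+\beta_iY_i$ is at most $-u^{-3}$, and all its derivatives in $(x,u)$ are $O(u^C)$. This defines $u$ as a smooth function of $(x,y)$ for small $y>0$, with $u\geq y^{-1/2}$ and with derivatives $O(u^C)$. So the new Hamiltonian $e^{-u}$ vanishes to infinite order on $\{y=0\}$, and its odd extension is smooth. For $u\geq u_1+1$ the passage time has increased by $\pa_hY_i=T_i-t_i$.
\end{proof}

\subsection{Construction of the example}
Let $h_0=e^{-10n_0}$ with $n_0$ large. Take flow boxes as in Section \ref{sec:2.3} at the origin and at the two points $(0,\pm1)$; the last two are one-sided. Let $\Psi$ be the time-1 map of
$$K(\tau,h)=\nu\,h\,\psi(h/h_0)\sin2\pi\tau,$$
where $\psi\in C_c^\infty((-1,1))$ is even and equal to $1$ near $0$, and $\nu>0$ is small. Then $\Psi$ commutes with $h\mapsto-h$ and changes $u$ by less than $1/2$. Its restriction $\Psi_0$ to $\{h=0\}$ is not a rotation. Modify $\phi^1_H$ as in Lemma \ref{lem:surgery}, using $K$ in the two boundary boxes and $-K$ in the central box. Call $f$ the result.

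For $0<h<h_0$, the first return map to the fundamental domain of the upper box is
$$\cR=S_2\circ\Psi^{-1}\circ S_1\circ\Psi,\qquad S_i(\tau,h)=(\tau-t_i(h),h).$$
By Lemma \ref{lem:times}, $\Psi^{-1}S_1\Psi$ is supported in the annuli $u\in(10n,10n+5)$, and $S_2$ in the annuli $u\in(10n+5,10n+10)$. All these annuli are invariant, and on each of them $\cR$ is conjugate to a map $S_i$. So $\cR$ has zero entropy. The lower half-disc is symmetric. The set $\{H=0\}$ is an invariant finite graph, and on $\{|H|\geq h_0\}$ we have $f=\phi_H^1$. Hence $f\in\cZ(\D)$.

\subsection{End of the proof of Theorem \ref{theo:B}}
Let $g$ be $C^{1+\gamma}$-close to $f$. Near the boundary use coordinates $(x,y)$ in which the area form is $dx\wedge dy$ and $\pa\D=\{y=0\}$. The boundary map $g_0$ has a repelling fixed point $x_-$ and an attracting fixed point $x_+$. They bound an arc $\ell$, close to the upper half-circle, with no fixed point in its interior. With $\mu=g_0'(x_+)$, set
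$$w(x)=\lim_{n\to\infty}\mu^{-n}(g_0^n(x)-x_+),\qquad w'(x)=\prod_{n\geq0}\frac{g_0'(g_0^n(x))}\mu,\qquad X_+=\frac w{w'}.$$
Define $X_-$ in the same way from $g_0^{-1}$ and $x_-$. Then $X_\pm\circ g_0=g_0'X_\pm$, and $X_\pm(x)\sim x-x_\pm$ near $x_\pm$. The product converges uniformly for $g$ in a $C^{1+\gamma}$-neighborhood of $f$, so $X_\pm$ depend continuously on $g$ in the interior of $\ell$.

For $g=f$, the field $X_\pm$ is a constant multiple of the Hamiltonian vector field near $x_\pm$. In the fundamental domain of the upper box, $X_+/X_-$ is therefore a non-zero multiple of $1/\Psi_0'$. Thus $X_+/X_-$ is not constant, for $f$ and for all nearby $g$.

Let $E$ be a smooth first integral of $g^m$. It is constant on $\ell$. If it is not flat along $\ell$, then along $\ell$
$$E={\rm cst}+\varphi(x)y^j+O(y^{j+1}),\qquad j\geq1,\quad\varphi\not\equiv0.$$
Invariance and area preservation give $\varphi\circ g_0^m=((g_0^m)')^j\varphi$. Along an orbit converging to $x_\pm$ we get $\varphi=O(|x-x_\pm|^j)$, so the smooth function $\varphi$ vanishes to order at least $j$ at $x_\pm$. The function $\varphi/X_\pm^j$ is invariant by $g_0^m$ and has a limit at $x_\pm$, so it is constant. Hence $X_+/X_-$ is constant, a contradiction. \hfill$\Box$

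\section{Proof of Theorem \ref{theo:C}}\label{sec:7}

Let $\cJ$ be the set of maps $f\in\cZ(\A)$ which equal $f_*$ near $\pa\A$, lie at $C^1$-distance less than $1/10$ from $f_*$, and have the following property. There is a family of regular annuli, with disjoint orbits whose union is dense, one of which is essential and invariant and contains a circle of rotation number $\alpha$. Let $X$ be the $C^\infty$-closure of $\cJ$. It is a Baire space of twist maps, each of which has an invariant circle $\Gamma_\alpha$ by (T1).

We shall use one observation. Suppose that a compact invariant annulus carries a smooth first integral, constant on each boundary circle, with nowhere dense critical set. By Sard's theorem, the complement of the critical and boundary levels is a dense disjoint union of regular annuli.

In particular, inserting a small pendulum in an annulus of the family, away from $\Gamma_\alpha$, gives a map of $\cJ$. Likewise, the construction of Sections \ref{sec:2} and \ref{sec:3}, applied to $f_*$ away from $\{y=\alpha\}$, gives a map $f_1\in\cJ$; here one uses the integrals $H_r$ of Proposition \ref{prop:nf}, extended along orbits. Property (c) holds near $f_1$ by Section \ref{sec:5}. It is thus enough to prove that zero entropy, (b) and (a) are residual in $X$.

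\subsection{Zero entropy}
The maps of $X$ are infinitely tangent to $f_*$ along $\pa\A$, so they define smooth maps of $\T^2$. Topological entropy is upper semicontinuous in the $C^\infty$ topology \cite{Y87}, \cite{Ne}. It vanishes on $\cJ$, hence on a residual subset of $X$.

\subsection{First integrals}
Let $O\subset\A$ be open. Having a hyperbolic periodic point in $O$ is an open condition. It is dense in $X$: for $f\in\cJ$, $O$ meets an iterate of an annulus of the family, where we can insert a pendulum with a saddle in $O$. So hyperbolic periodic points are dense for a residual set of maps. The differential of a $C^1$ first integral vanishes at each of them, which gives (b).

\subsection{The circle $\Gamma_\alpha$}
Let $X_n$ be the set of $f\in X$ for which $\Gamma_\alpha$ is the graph of a function of $C^{1+1/n}$-norm at most $n$. It is closed, by (T1) and (T2). We show that any $f\in\cJ$ can be $C^j$-approximated, for every $j$, by maps of $\cJ\setminus X_n$.

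Use the coordinates $(x,y)$ of the regular annulus containing $\Gamma_\alpha=\{y=y_\alpha\}$. As in Section \ref{sec:2.2} we may assume $\rho'>0$, with $\rho(y_\alpha)=\alpha$. Fix $\beta$ equal to $1$ near $y_\alpha$. Choose $p/q$ with $q$ large and $|\alpha-p/q|<q^{-j-3}$; by symmetry assume $\alpha>p/q$. Define $F_0$ by \eqref{eq:pend}, with $y_0=\rho^{-1}(p/q)$ and $\eta=q^{-j-3}$. The perturbation of the Hamiltonian is $O(1/q)$ in $C^{j+2}$, so $F_0\to F$ in $C^j$ as $q\to\infty$.

The circle of rotation number $\alpha$ of $F_0$ is a regular level $\{H=e,\ y>y_0\}$ with $e>0$, so the new map belongs to $\cJ$. The flow crosses a cell of width $1/q$ on this level in time
$$t=\frac1{q(\alpha-p/q)}>q^{j+2}.$$
For large $q$ the level therefore lies where $\beta=1$, and its equation is
$$k(y)=e+2\eta\sin^2\pi qx,\qquad k(y):=\int_{y_0}^y(\rho-p/q).$$
Since $k'\asymp\sqrt k$ for $y>y_0$, uniformly in $q$,
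$$t=\int_0^{1/q}\frac{dx}{k'(y)}\leq\frac C{q\sqrt\eta}\ln\Big(2+\frac\eta e\Big).$$
Comparing the two estimates gives $e/\eta\leq2\exp(-q)$ for large $q$.

The slope of the curve is $0$ at $x=0$, and it is comparable to $q\sqrt\eta$ at $x=q^{-1}\sqrt{e/\eta}$. Its direction thus turns by a negative power of $q$ over a distance $O(\exp(-q/2))$. The change of coordinates is a fixed diffeomorphism, so the same holds in the original coordinates of $\A$. For large $q$ the new map is not in $X_n$.

Each $X_n$ is therefore nowhere dense, and (a) holds outside $\bigcup_nX_n$. \hfill$\Box$

\appendix

\section{Proof of Lemma \ref{lem:integral}}\label{app}

We follow Sternberg's method \cite{St}, keeping track of the dependence on the map. In the coordinates $z=(\xi,\zeta)$ of Section \ref{sec:2.3}, $H$ is a function of $\xi\zeta$ and $\Theta_1$ preserves $\xi\zeta$. It suffices to find a first integral of $\Theta$ which is $C^2$-close to $\xi\zeta$. After an affine symplectic change of coordinates, tending to the identity as $g\to f_1$, we may assume that $\Theta(0)=0$ and $D\Theta(0)={\rm diag}(\mu,\mu^{-1})$ with $\mu>1$.

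\smallskip\noindent{\it The polynomial part.}
There is a unique polynomial $H^0=\xi\zeta+(\text{terms of degree 3 and 4})$, without the monomial $\xi^2\zeta^2$, such that
$$\psi:=H^0\circ\Theta-H^0=O(|z|^5).$$
Indeed, the operator $v\mapsto v\circ D\Theta(0)-v$ multiplies $\xi^i\zeta^j$ by $\mu^{i-j}-1$. The only possible obstruction is the coefficient of $\xi^2\zeta^2$, and it vanishes because the formal Birkhoff Normal Form of a symplectic saddle preserves $\xi\zeta$. The polynomial $H^0$ depends continuously on the $3$-jet of $\Theta$. For $\Theta=\Theta_1$ we have $H^0=\xi\zeta$ and $\psi=0$.

Write $\Theta=\Theta^{[3]}+\varrho$, where $\Theta^{[3]}$ is the Taylor polynomial of degree $3$. Then
$$\psi=\big(H^0\circ\Theta^{[3]}-H^0\big)+\int_0^1DH^0(\Theta^{[3]}+t\varrho)\,dt\cdot\varrho.$$
The first term is a polynomial with no monomial of degree at most $4$. In the second, the integral vanishes at $0$, and $|z|^{j-4}D^j\varrho$ depends continuously on $\Theta\in C^4$ in the uniform norm. Hence
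\begin{equation}\label{eq:psi}
|D^j\psi(z)|\leq\delta|z|^{5-j}\quad(0\leq j\leq2),\qquad\text{with }\delta\to0\text{ as }g\to f_1.
\end{equation}

\smallskip\noindent{\it The remainder.}
Cut off the non-linear part of $\Theta$ outside a small fixed ball. This gives a diffeomorphism $\hat\Theta$ of $\R^2$, as $C^1$-close to $D\Theta(0)$ as we wish, with uniformly bounded second derivatives. Cut off $\psi$ inside the ball where $\hat\Theta=\Theta$. With a partition of unity homogeneous of degree $0$, write $\psi=\psi_s+\psi_u$, with supports in the cones
$$C_s=\{|\xi|\leq2|\zeta|\},\qquad C_u=\{|\zeta|\leq2|\xi|\}.$$
Both terms satisfy \eqref{eq:psi} up to a constant. Set
$$v=\sum_{n\geq0}\psi_s\circ\hat\Theta^n-\sum_{n\geq1}\psi_u\circ\hat\Theta^{-n}.$$

We have $\hat\Theta^{-1}(C_s)\subset C_s$. If $\hat\Theta^n(z)\in C_s$, the earlier iterates are thus in $C_s$, and $|\hat\Theta^n(z)|\leq C\mu_-^{-n}|z|$. Also $\|D^j\hat\Theta^n\|\leq C\mu_+^{jn}$ for $j=1,2$. Here $\mu_-<\mu<\mu_+$ can be taken so close to $\mu$ that $\mu_+^2<\mu_-^3$. On the unit ball,
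$$\|\psi_s\circ\hat\Theta^n\|_{C^2}\leq C\delta\,(\mu_+^2/\mu_-^3)^n.$$
The second sum is treated in the same way. So $v$ is $C^2$, $\|v\|_{C^2}\leq C\delta$, and $v-v\circ\hat\Theta=\psi$. On a fixed neighborhood of $0$, $H^0+v$ is a first integral of $\Theta$, and it tends to $\xi\zeta$ in $C^2$. \hfill$\Box$

\end{document}
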